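\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{quest}[thm]{Question}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Sh}{\mathcal{D}}
\newcommand{\Lat}{\mathcal{L}}

\begin{document}

\title[Stochastic sea of the Fibonacci trace map]{A Stochastic Sea of Almost Full Measure in the Fibonacci Trace Map}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Fibonacci trace map has positive metric entropy on the compact component of every level surface of the Fricke-Vogt invariant whose level is negative and close to zero. As the level tends to zero, the entropy tends to its largest possible value, and a single Bernoulli component fills all but a vanishing fraction of the area. The same holds for the trace map of every hyperbolic matrix. Together with the elliptic islands found by Yessen, this gives mixed behavior of the Fibonacci trace map for an open and dense set of such levels.
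\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

The subject of this paper is the behavior of Lebesgue typical orbits of the \emph{Fibonacci trace map}
\begin{equation*}
T:\R^3\to\R^3,\qquad T(x,y,z)=(2xy-z,x,y).
\end{equation*}
It describes how the substitution $\alpha\mapsto\alpha\beta$, $\beta\mapsto\alpha$ acts on the half-traces of a pair of matrices in $\mathrm{SL}(2,\C)$ and of their product. In the same way every matrix in $\mathrm{GL}(2,\Z)$, viewed as a mapping class of the punctured torus, defines a polynomial automorphism of $\R^3$, its \emph{trace map} \cite{Goldman2003,Cantat2009}. All trace maps preserve the volume and the \emph{Fricke-Vogt invariant}
\begin{equation*}
I(x,y,z)=x^2+y^2+z^2-2xyz-1,
\end{equation*}
so they act on the cubic surfaces $S_V=\set{I=V}$.

Positive levels govern the spectrum of the Fibonacci Hamiltonian \cite{DGY2016}. There the bounded orbits form a uniformly hyperbolic Cantor set \cite{Casdagli1986,Damanik2009,Cantat2009}. For $V\le0$ put $\Sph_V=S_V\cap[-1,1]^3$ and $T_V=T|_{\Sph_V}$. With $\mathbb{T}^2=\R^2/2\pi\Z^2$, the map
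\begin{equation}\label{eq:factor}
(a,b)\mapsto(\cos(a+b),\cos a,\cos b)
\end{equation}
identifies $\mathbb{T}^2/\pm$ with $\Sph_0$, a sphere with four conic points. It carries the linear map $(a,b)\mapsto(a+b,a)$ to $T_0$.

For $V\in(-1,0)$ the set $\Sph_V$ is a smooth sphere, a relative $\mathrm{SU}(2)$ character variety. The volume induces on it an invariant analytic area, which we normalize to a probability measure $\mu_V$. The whole mapping class group is ergodic for $\mu_V$ \cite{Goldman1997}, but a single hyperbolic element need not be \cite{Brown1998,FGLM}. Yessen \cite{Yessen2015} established the conservative Newhouse phenomena for $T_V$ with $V<0$ close to zero. In particular, for a residual set of such $V$, he obtained a transitive set of Hausdorff dimension two which is approximated by horseshoes and accumulated by elliptic islands.

Let $\chi_V$ denote the upper Lyapunov exponent of $T_V$. The main question left open in \cite{Yessen2015} is whether the \emph{stochastic sea} $\set{\chi_V>0}$ has positive area. By Pesin's formula $h_{\mu_V}(T_V)=\int\chi_V\,d\mu_V$ \cite{Pesin1977}, this is the same as asking for positive metric entropy. To our knowledge this was not known for any $V\in(-1,0)$.

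\subsection{Statement of the main result (Theorem \ref{thm:main})}

\begin{thm}\label{thm:main}
There is $V_0\in(-1,0)$ such that for every $V\in(V_0,0)$ the following hold.
\begin{enumerate}\itemsep0.5em
\item The metric entropy $h_{\mu_V}(T_V)$ is positive. As $V\to0^-$,
\begin{equation*}
\int\Big|\chi_V-\log\frac{1+\sqrt5}{2}\Big|\,d\mu_V\to0,\qquad\text{and so}\qquad h_{\mu_V}(T_V)\to\log\frac{1+\sqrt5}{2}.
\end{equation*}

\item There is an invariant set $\mathcal{E}_V\subset\Sph_V$ of positive measure on which $\chi_V$ is a positive constant, and $\mu_V(\mathcal{E}_V)\to1$ as $V\to0^-$.

\item The restriction of $T_V$ to $\mathcal{E}_V$, with the normalized area, is Bernoulli.

\item The support of $\mu_V|_{\mathcal{E}_V}$ is a transitive set contained in the closure of the hyperbolic periodic points, and $T_V$ has horseshoes of Hausdorff dimension arbitrarily close to two.
\end{enumerate}
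Furthermore, for all $V$ in an open and dense subset of $(V_0,0)$:
\begin{enumerate}\setcounter{enumi}{4}
\item The map $T_V$ has mixed behavior: both the stochastic sea and the union of the KAM circles have positive area.
\end{enumerate}
Statements (1)--(4) hold for the trace map of any hyperbolic matrix in $\mathrm{GL}(2,\Z)$, with the spectral radius in place of the golden mean and with $V_0$ depending on the matrix.
\end{thm}

Thus full dimension is replaced by almost full area, and the residual set of parameters by a whole interval. The limit in (1) is the largest possible, since it equals the topological entropy of $T$ on the complexified surface \cite{Cantat2009}. By (5), statement (2) cannot be improved to $\mu_V(\mathcal{E}_V)=1$. The islands in (5) are those of \cite{Yessen2015}; statements (1)--(4) do not depend on that paper.

\subsection{Comparison with the Taylor-Chirikov standard family}\label{sec:connections}

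The results of \cite{Yessen2015} parallel those of Duarte \cite{Duarte1994} and Gorodetski \cite{Gorodetski2012} on the standard family
\begin{equation*}
f_k(x,y)=(x+y+k\sin2\pi x,\ y+k\sin2\pi x)\bmod\Z^2.
\end{equation*}
For that family the entropy problem at large parameters was solved in two recent preprints.

\begin{thm}[OpenAI \cite{OpenAI2026}]
The map $f_k$ has positive metric entropy for all sufficiently large $k$.
\end{thm}

\begin{thm}[Slijep\v{c}evi\'c \cite{Slijepcevic2026}]
The metric entropy of $f_k$ is $\log k+O(1)$ as $k\to\infty$.
\end{thm}

We use neither theorem, but the general architecture of our proof is due to these works. Following \cite{OpenAI2026}, we study the \emph{shortfall} of the growth of derivatives by means of two estimates. The first says that two long orbit segments of almost full growth rarely cancel each other. The second says that losses of growth at the two ends of such a segment obey a product bound. The plan of proving the first estimate at matched scales, where a Hausdorff limit of positive measure would force an analytic identity, is also from \cite{OpenAI2026}. Closing the argument by a quadratic inequality for the mean shortfall is from \cite{Slijepcevic2026}. We obtain that inequality by a short covering argument, in place of the balance across dyadic scales used there.

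The main new work is in the cancellation estimate. For $f_k$ with large $k$, one explicit nonlinear term describes the stable direction to leading order. For the trace map the expansion per step is bounded, and at $V=0$ both invariant foliations are linear, so to leading order nothing prevents one from being carried onto the other. We compute the first variation in $V$ of the stable direction. It is a cotangent series, of the kind that occurs in Eisenstein cocycles \cite{Sczech1992}, with a dense set of poles on every unstable line. (The use of the roughness of the stable direction along unstable curves goes back to \cite{Hurder1990,Tsujii2018}.) Comparing poles and residues shows that frequent cancellation can only come from a reversing symmetry. The Fibonacci trace map does have such symmetries, and we exclude them by a second linearization.

\subsection{Mixed behavior, and some related questions}

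Analytic symplectic maps with mixed behavior were constructed by Berger \cite{Berger2023}, and the results just quoted give mixed behavior in the standard family. Theorem \ref{thm:main} (5) gives it for a quadratic polynomial automorphism acting on a real algebraic sphere, as was proposed in \cite{Yessen2015}. Our theorem does not cover the whole range of levels.

\begin{quest}
Is $h_{\mu_V}(T_V)>0$ for every $V\in(-1,0)$?
\end{quest}

Our method needs the shortfall to be small over short times, and we know this only near $V=0$. It also uses compactness, so it gives no value for $V_0$.

Franks asked whether the periodic points of $T_V$ are dense in $\Sph_V$ (see \cite{Yessen2015}). We do not settle this, but by (2) and (4) the measure of their closure tends to one as $V\to0^-$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Until Section \ref{sec:last}, $T$ is the trace map of an arbitrary hyperbolic matrix. We fix a positive power $f$ of $T$ whose matrix $A$ is congruent to the identity modulo $2$ and has eigenvalues $\lambda\ge4$ and $\lambda^{-1}$. We write $\lg=\log_\lambda$ and $\mu=\mu_V$, and we put $\eta=10^{-3}$. The level $V$ always lies in $[-\frac12,0]$.

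\subsection{Construction of finite time stable and unstable curves}

\subsubsection{Flat coordinates}

Let $\Lat=\pi\Z^2$. Let $\Gamma$ be the group of transformations of $\mathbb{T}^2/\pm$ induced by the affine maps $g(p)=\bar gp+\omega$ with $\bar g\in\mathrm{GL}(2,\Z)$ and $\omega\in\Lat$. It acts on $\Sph_0$ through \eqref{eq:factor}. This action extends to an action on $\R^3$ by polynomial automorphisms preserving $I$ and each $\mu_V$ \cite{Goldman2003,Cantat2009}. The affine maps that send $(a,b)$ to
\begin{equation}\label{eq:generators}
(b,a),\qquad(a,-b),\qquad(a,-a-b),\qquad(a,b+\pi)
\end{equation}
generate all the others. They send $(x,y,z)$ to $(x,z,y)$, $(2yz-x,y,z)$, $(z,y,x)$ and $(-x,y,-z)$, respectively.

Put $r=\sin^2a+V$, and on $\set{r>0}$ define
\begin{equation*}
\Pi_V(a,b)=(R\cos(a+b),\ \cos a,\ R\cos b),\qquad R=\sqrt{1+V/\sin^2a}.
\end{equation*}
These are the action-angle coordinates of a Dehn twist; compare \cite{Goldman1997}. We have $I\circ\Pi_V=V$, and the Jacobian of $\Pi:(a,b,V)\mapsto\Pi_V(a,b)$ has absolute value $\frac12$. For $V<0$ the map $\Pi_V$ identifies the cylinder $\set{r>0}\subset\mathbb{T}^2/\pm$ with $\Sph_V$ minus two points, and $\mu$ becomes the normalized Lebesgue measure.

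We work in these coordinates. An element $g\in\Gamma$ lifts locally to a map of $\R^2$, again denoted by $g$, or by $g_V$ when the level matters. The lift is unique up to sign and translation, so norms, angles and slopes do not depend on it. The last three maps in \eqref{eq:generators} are given by the same affine formulas on every level.

Write $[v,w]=v_aw_b-v_bw_a$. Choose unstable and stable eigenvectors $e_u,e_s$ of $A$ with $[e_u,e_s]=1$, and declare this basis orthonormal. Matrices, and pairs of coordinates other than $(a,b)$, refer to it. Everything proved for $f$ applies to $f^{-1}$ with the basis $(e_u^-,e_s^-)=(e_s,-e_u)$. The superscripts $+$ and $-$ refer to $f$ and $f^{-1}$.

Let $\Sigma$ be the set of $\sigma\in\Gamma$ whose linear part has determinant one and exchanges the eigenlines of $A$. It may be empty, but it is not empty in the Fibonacci case. For $\sigma\in\Sigma$ we have $\bar\sigma^2=-\mathrm{Id}$. We also have $\sigma f=f^{-1}\sigma$, because $A$ acts trivially on $\Lat/2\Lat$. The powers of $A$ have finite index in the centralizer of $A$. Hence there is a finite set $\Sigma_0\subset\Sigma$ such that every element of $\Sigma$ has the form
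\begin{equation*}
\sigma_0f^{2l}=f^{-l}\sigma_0f^l,\qquad\sigma_0\in\Sigma_0,\ l\in\Z.
\end{equation*}
Put $\Gamma_0=\set{\mathrm{id},f,f^{-1}}\cup\Sigma_0\cup\Sigma_0^{-1}$.

\begin{lem}\label{lem:radius}
If $C_0$ is large enough, the function $\rho(p)=\min_{g\in\Gamma_0}(r(gp)/2)^{C_0}$ has the following properties, with $C,c>0$ independent of $V$.
\begin{enumerate}[(i)]
\item If $\rho(p)>0$, each $g\in\Gamma_0$ has a lift that is holomorphic on the complex ball $B(p,\rho(p))$ and satisfies there
\begin{equation*}
\norm{Dg-\bar g}+\norm{D^2g}\le\abs V/\rho(p).
\end{equation*}
At the real points of this ball, $\rho\ge\rho(p)/2$.
\item $\mu\set{\rho<t}\le Ct^c$.
\item For $\sigma\in\Sigma_0$, the set of $p$ whose distance from $\sigma p$ in $\R^3$ is less than $t$ has measure at most $Ct^{1/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The map $\Pi$ is holomorphic and bounded on the ball of radius $cr(p)$ about $(p,V)$ in $\C^3$. Its Jacobian is constant, so it has a holomorphic inverse on a ball of radius $cr(p)^C$ about $\Pi_V(p)$. Since $g$ is polynomial, $\Pi^{-1}g\Pi$ is holomorphic, with bounded oscillation, on the ball of radius $\rho_0=c\min(r(p),r(gp))^C$ about $(p,V)$.

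If $\abs V\le\rho_0/4$, this ball meets the level zero, where a suitable lift is affine with linear part $\bar g$. Cauchy's estimates then bound the left side in (i) by $C\abs V\rho_0^{-3}$ on $B(p,\rho_0/4)$. If $\abs V>\rho_0/4$, they give the same bound directly. They also bound the gradient of $r\circ g$ there by $C/\rho_0$. Both assertions follow for large $C_0$.

(ii) We have $\mu\set{r<t}\le Ct^{1/2}$, and $\mu$ is $\Gamma$-invariant.

(iii) An integer matrix with square $-\mathrm{Id}$ is conjugate in $\mathrm{GL}(2,\Z)$ to $(a,b)\mapsto(b,-a)$. So $\sigma$ is conjugate in $\Gamma$ to a map whose second component is $\pm z$. It therefore suffices to bound the measure of $\set{\abs{\cos a\mp R\cos b}<t}$. If $r\ge t$, then $R\ge t^{1/2}$, and the corresponding set of $b$ has length at most $C(t/R)^{1/2}\le Ct^{1/4}$. The set $\set{r<t}$ was estimated above.
\end{proof}

\subsubsection{Regular orbits}

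For $H\ge1$ and $0\le n\le\infty$, let $\Reg^\pm(H,n)$ be the set of points $p$ such that for all integers $0\le k\le n$,
\begin{equation*}
\rho(f^{\pm k}p)\ge H^{-1}\lambda^{-\eta k},\qquad H^{-1}\lambda^{(1-\eta)k}\le\norm{Df^{\pm k}(p)}\le H\lambda^{(1+\eta)k}.
\end{equation*}
\emph{From now on, constants may depend on $A$ and $H$, but not on $V$, the point, or the length of the orbit. The level $V<0$ is assumed close to zero in terms of $A$ and $H$.}

Let $B_k\in\mathrm{SL}(2,\C)$ and $P_k=B_{k-1}\cdots B_0$, and let $s_k$ be a unit vector most contracted by $P_k$. Recall that $\norm{P^{-1}}=\norm P$ in $\mathrm{SL}(2,\C)$. Since $\abs{P_{k+1}s_k}\le\norm{B_k}/\norm{P_k}$, we have
\begin{equation}\label{eq:angles}
\sin\angle(s_k,s_{k+1})=\abs{\det(s_k,s_{k+1})}\le\frac{\norm{B_k}}{\norm{P_k}\norm{P_{k+1}}}.
\end{equation}

\begin{lem}\label{lem:matrices}
Suppose that $\norm{B_k}\le H\lambda^{\eta k}$ for $k<n$, and that $H^{-1}\lambda^{(1-\eta)k}\le\norm{P_k}\le H\lambda^{(1+\eta)k}$ for $k\le n$.
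\begin{enumerate}[(i)]
\item For $k\le n$ we have $\norm{P_nP_k^{-1}}\le C\lambda^{-(1-4\eta)k}\norm{P_n}$.
\item If $\norm{B_k'-B_k}\le t\lambda^{-6\eta k}$ for $k<n$, with $t\le c$, then the corresponding products satisfy $\norm{P_k'-P_k}\le Ct\norm{P_k}$ for $k\le n$.
\end{enumerate}
\end{lem}

\begin{proof}
Summing \eqref{eq:angles} gives $\angle(s_k,s_n)\le C\lambda^{-(2-3\eta)k}$, so $\abs{P_ks_n}\le C\lambda^{-(1-4\eta)k}$. The singular value decomposition of $P_n$ gives
\begin{equation*}
\norm{P_nP_k^{-1}}=\norm{P_kP_n^{-1}}\le\norm{P_n}\abs{P_ks_n}+\norm{P_k}/\norm{P_n},
\end{equation*}
and (i) follows. For (ii), write $P_l'-P_l=\sum_{k<l}P_lP_{k+1}^{-1}(B_k'-B_k)P_k'$. If $\norm{P_k'}\le2\norm{P_k}$ for $k<l$, then (i) bounds the norm of this sum by $Ct\norm{P_l}\sum_k\lambda^{-\eta k}$. Now use induction on $l$.
\end{proof}

Let $p\in\Reg^+(H,n)$. We say that a real or complex point $q$ \emph{shadows $p$ up to time $n$} if $\abs{f^kq-f^kp}\le(2H)^{-1}\lambda^{-7\eta k}$ for $k\le n$. By Lemmas \ref{lem:radius} and \ref{lem:matrices}, we then have, for $k\le n$,
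\begin{equation}\label{eq:shadow}
\begin{gathered}
\norm{Df(f^kq)-Df(f^kp)}\le\abs V\lambda^{-6\eta k},\\
\norm{Df^k(q)-Df^k(p)}\le C\abs V\norm{Df^k(p)}.
\end{gathered}
\end{equation}
If such a $q$ is real, then $q\in\Reg^+(2H,n)$. By \eqref{eq:shadow} and induction on time, for $k\le n$ every point of the complex ball $\mathcal{B}_k=B(p,c\lambda^{-1.01k})$ shadows $p$ up to time $k$.

For $k\ge1$, call a row or a column of $Df^k(p)$ \emph{dominant} if its length is at least $\frac12\norm{Df^k(p)}$. For $k=0$, only the first row and column are called dominant. The \emph{slope} of a row $(\alpha,\beta)$ is $\kappa=-\beta/\alpha$, so that $(\kappa,1)$ spans its kernel. Let $\kappa_k(p)$ be the slope of the longer row of $Df^k(p)$, taking the first row in case of a tie. This row is dominant, and $(\kappa_k(p),1)$ serves as the stable direction for time $k$.

\begin{lem}\label{lem:forward}
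Let $p\in\Reg^+(H,n)$ and $0\le K\le n<\infty$. The following hold with $C$ independent of $K$.
\begin{enumerate}[(i)]
\item Every dominant row of $Df^n(p)$ makes an angle at most $C\abs V$ with the line spanned by $(1,0)$. Moreover,
\begin{equation*}
\abs{\kappa_n(p)-\kappa_K(p)}\le C\abs V\lambda^{-K},\qquad\abs{Df^n(p)(\kappa_n(p),1)}\le C/\norm{Df^n(p)}.
\end{equation*}
\item If $q\in\Reg^+(H,n')$ with $n\le n'<\infty$, and $\abs V$ is small in terms of $K$, then
\begin{equation*}
\abs{(\kappa_n-\kappa_K)(p)-(\kappa_{n'}-\kappa_K)(q)}\le C\abs V\big(\lambda^{-K/2}\abs{p-q}+\lambda^{-3n/2}\big).
\end{equation*}
\end{enumerate}
\end{lem}

\begin{proof}
Let $1\le k\le n$. Let $w$ be a row of $Df^k$ and $w'$ a row of $Df^{k-1}$ or of $Df^k$, both dominant at $p$. We claim that on $\mathcal{B}_k$,
\begin{equation}\label{eq:rows}
\abs{\det(w,w')}\le C\abs V\lambda^{8\eta k}.
\end{equation}
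Up to sign, this determinant is $0$, $1$, or an entry of $Df\circ f^{k-1}$. So it is $O(\lambda^{\eta k})$, which suffices if $\abs V\lambda^{7\eta k}\ge c$. Otherwise, Lemma \ref{lem:matrices}(ii) for the constant sequence $A$ gives $\norm{Df^j(p)-A^j}\le\lambda^j/10$ for $j\le k$. Then only first rows are dominant. The determinant is then zero or, up to sign, the upper right entry of $Df\circ f^{k-1}$, which is $O(\abs V\lambda^{\eta k})$. This proves \eqref{eq:rows}.

It follows that at $p$ the angle between $w$ and $w'$ is at most $C\abs V\lambda^{-1.99k}$. Summing over $k$ gives the first two assertions of (i). The third holds because a matrix of determinant one with a row $(\alpha,\beta)$ maps $(-\beta/\alpha,1)$ to a vector of length $1/\abs\alpha$.

By \eqref{eq:shadow}, the slope of the row that defines $\kappa_k(p)$ is a holomorphic function $\hat\kappa_k$ on $\mathcal{B}_k$. By \eqref{eq:rows}, $\abs{\hat\kappa_k-\hat\kappa_{k-1}}\le C\abs V\lambda^{-1.99k}$ there. The same bound holds for $\abs{\hat\kappa_k-\kappa_k}$ at real points of $\mathcal{B}_k$, since the longer row at such a point is dominant at $p$.

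Let $l$ be the largest integer in $(K,n]$ with $q\in\frac12\mathcal{B}_l$, and put $l=K$ if there is none. For small $\abs V$, only the first row is dominant at time $K$. So by Cauchy's estimate the left side in (ii) is at most
\begin{equation*}
C\abs V\Big(\sum_{K<k\le l}\lambda^{-0.98k}\abs{p-q}+\lambda^{-1.99l}\Big).
\end{equation*}
Either $l=n$ or $\abs{p-q}\ge c\lambda^{-1.01l}$, and (ii) follows in both cases.
\end{proof}

The next lemma assumes regularity only as seen from the end of an orbit segment.

\begin{lem}\label{lem:backward}
Suppose that $f^jp\in\Reg^-(H,j)$, and put $P=Df^j(p)$.
\begin{enumerate}[(i)]
\item Every dominant column of $P$ makes an angle at most $C\abs V$ with $\R e_u$. In particular, the first row of $P$ is dominant.
\item The map $f^j$ is holomorphic on $B(p,c/\norm P)$. On this ball $\norm{Df^j-P}\le C\abs V\norm P$, and $\norm{Df^k}\le C\lambda^{(k-j)/2}\norm P$ for $0\le k\le j$.
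\end{enumerate}
\end{lem}

\begin{proof}
The rows of $P^{-1}$ are the columns of $P$ turned by a right angle. So the first assertion of (i) is Lemma \ref{lem:forward}(i) for $f^{-1}$. The second follows because the longer column has length at least $\norm P/\sqrt2$.

For (ii), consider the radii $t\le c/\norm P$ such that all $q\in B(p,t)$ satisfy
\begin{equation*}
\abs{f^kq-f^kp}\le(2H)^{-1}\lambda^{-7\eta(j-k)},\qquad0\le k\le j.
\end{equation*}
Small radii have this property. For such $q$, Lemma \ref{lem:matrices}(ii) compares the sequence $Df(f^{j-1}q)^{-1},\dots,Df(q)^{-1}$ with the same sequence for $p$, and gives the first estimate. Lemma \ref{lem:matrices}(i), applied to the sequence for $q$, then gives the second. Integrating it, we get $\abs{f^kq-f^kp}\le Cc\lambda^{(k-j)/2}$. For small $c$ this is at most half the assumed bound. By continuity, the property holds up to $t=c/\norm P$.
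\end{proof}

\subsubsection{Local product structure}

\begin{lem}\label{lem:box}
There is $\delta_1>0$ with the following property. If $\rho(p_0)\ge1/H$, the disc of radius $\delta_1$ about $p_0$ lies in a set $\mathcal{Q}$, called a \emph{box}, which has a $2$-bi-Lipschitz homeomorphism $(U^+,U^-)$ onto a square of side $4\delta_1$. If $p,q\in\mathcal{Q}$, $p\in\Reg^\pm(H,n)$ with $n\le\infty$, and $U^\pm(q)=U^\pm(p)$, then $q$ shadows $p$ under $f^{\pm1}$ up to time $n$.
\end{lem}

\begin{proof}
Lift the regular sets to $\R^2$. Let $\tilde\kappa(w)$ be the truncation to $[-\frac1{10},\frac1{10}]$ of
\begin{equation*}
\inf\set{\kappa_k(q)+\lambda^{-3k/2}+\abs{w-q}:\ k\ge0,\ q\in\Reg^+(2H,k)}.
\end{equation*}
This function is $1$-Lipschitz. Lemma \ref{lem:forward}, with $K=0$, shows that $\abs{\tilde\kappa-\kappa_k}\le\lambda^{-3k/2}$ on $\Reg^+(2H,k)$. Therefore $\abs{Df^k(\tilde\kappa,1)}\le C\lambda^{-k/3}$ on that set.

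Follow the integral curve of the vector field $(\tilde\kappa,1)$ from a point $p\in\Reg^+(H,n)$, $n<\infty$, for a time at most $10\delta_1$ in either direction. As long as its points $q$ shadow $p$, they lie in $\Reg^+(2H,n)$, so $\abs{f^kq-f^kp}\le C\delta_1\lambda^{-k/3}$ for $k\le n$. For small $\delta_1$ this is stronger than shadowing. By continuity the whole arc shadows $p$. The arc does not depend on $n$, so the case $n=\infty$ follows.

Take $p_0$ as the origin. Let $U^+(w)$ be the coordinate at which the integral curve through $w$ meets the $e_u$-axis. Define $U^-$ in the same way from $f^{-1}$ and the $e_s$-axis. By Gronwall's inequality, on the disc of radius $5\delta_1$ the map $(U^+,U^-)$ differs from the identity by a $\frac13$-Lipschitz map. Let $\mathcal{Q}$ be the preimage of $[-2\delta_1,2\delta_1]^2$ in this disc.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, (1)}

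We introduce the shortfall and prove the product bound in Section \ref{sec:technical}. In Section \ref{sec:variation} we compute the first variation of the stable direction, which we use in Section \ref{sec:cancel} to show that cancellations are rare. Section \ref{sec:closing} combines these estimates.

\subsubsection{Technical preparation}\label{sec:technical}

Put $\phi=\lg^+(\norm{Df}/\lambda)$. The \emph{shortfall} of the orbit of $p$ on the interval $[i,j]$ is
\begin{equation*}
\Sh(i,j)=(j-i)+2\sum_{i\le k<j}\phi(f^kp)-\lg\norm{Df^{j-i}(f^ip)}.
\end{equation*}
Submultiplicativity of the norm gives, for $i\le j\le l$,
\begin{equation}\label{eq:shortfall}
\begin{gathered}
\Sh(i,l)\ge\Sh(i,j)+\Sh(j,l),\qquad\Sh(i,j)\ge\sum_{i\le k<j}\phi(f^kp)\ge0,\\
\big|\lg\norm{Df^{j-i}(f^ip)}-(j-i)\big|\le\Sh(i,j),\\
\Sh(i,j+1)\le\Sh(i,j)+2+3\phi(f^jp).
\end{gathered}
\end{equation}
In particular, $\Sh$ increases with the interval. The \emph{mean shortfall} is
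\begin{equation*}
\Delta_N=\frac1N\int\Sh(0,N)\,d\mu.
\end{equation*}
By Lemma \ref{lem:radius}, $\int\phi\,d\mu\to0$ as $V\to0$, and $\Delta_N\to0$ for each fixed $N$. Our goal is to prove the latter uniformly in $N$.

For $\alpha>0$, let $F_n^+(\alpha)$ be the set where $\Sh(0,k)>\alpha k$ for some $1\le k\le n$. Define $F_n^-(\alpha)$ in the same way with $\Sh(-k,0)$. Along any orbit, at most $\Sh(0,N)/\alpha$ times are left endpoints of intervals $[i,j]\subset[0,N]$ with $\Sh(i,j)>\alpha(j-i)$. To see this, cover these times from left to right by disjoint intervals $[i,j)$ of this kind. The same bound holds for right endpoints. We refer to this as the \emph{Pliss count}. Integrating it gives
\begin{equation}\label{eq:pliss}
\sum_{t=0}^N\mu(F_t^\pm(\alpha))\le N\Delta_N/\alpha.
\end{equation}

\begin{prop}\label{prop:product}
Fix $H$ and $\alpha>0$. Given $N^+,N^-\ge0$, let $Z$ be the set of $p$ for which there are $1\le k^\pm\le N^\pm$ with
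\begin{equation*}
p\in\Reg^+(H,k^+)\cap\Reg^-(H,k^-),\qquad\Sh(0,k^+)>\alpha k^+,\qquad\Sh(-k^-,0)>\alpha k^-.
\end{equation*}
If $\abs V$ is small in terms of $H$ and $\alpha$, then $\mu(Z)\le C\,\mu(F^+_{N^+}(\alpha/2))\,\mu(F^-_{N^-}(\alpha/2))$.
\end{prop}

\begin{proof}
A bounded number of boxes cover $Z$. Let $\mathcal{Q}$ be one of them. By \eqref{eq:shadow}, passing to a shadowing orbit changes the shortfall by at most $C\abs V<\alpha/2$. So every fiber of $U^\pm$ that meets $Z\cap\mathcal{Q}$ lies in $F^\pm_{N^\pm}(\alpha/2)$. By Fubini's theorem, $U^\pm(Z\cap\mathcal{Q})$ has length at most $C\mu(F^\pm_{N^\pm}(\alpha/2))$. The image of $Z\cap\mathcal{Q}$ in the square lies in the product of these two sets.
\end{proof}

To control the distance from the singularities of the coordinates, we use
\begin{equation*}
\psi_H(p)=\max_{g\in\set{\mathrm{id}}\cup\Sigma_0}\lg^+\frac1{H\rho(gp)}.
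\end{equation*}
By Lemma \ref{lem:radius}(ii), these functions are integrable uniformly in $V$, and $\int\psi_H\,d\mu\to0$ as $H\to\infty$, uniformly in $V$. A time $t$ in an interval $J$ is \emph{tempered in $J$} if
\begin{equation*}
\psi_H(f^kp)\le\tfrac\eta2(\abs{k-t}+1)\qquad\text{for all }k\in J.
\end{equation*}
Each $k$ excludes at most $4\psi_H(f^kp)/\eta$ values of $t$, so
\begin{equation}\label{eq:tempered}
\#\set{t\in J:\ t\text{ is not tempered in }J}\le\frac4\eta\sum_{k\in J}\psi_H(f^kp).
\end{equation}

\subsubsection{First variation of the stable direction}\label{sec:variation}

Let $v$ be a real vector with $v_b/v_a$ irrational. For $p=(a,b)\in\C^2$ with $\sin a\ne0$ and $\operatorname{Im}[v,p]\ne0$, define
\begin{equation}\label{eq:theta}
\Theta(p,v)=v_a^2\sum_{j\in\Z}\frac{\cot w_j}{(a-\pi j)^3},\qquad w_j=b-\frac{v_b}{v_a}(a-\pi j).
\end{equation}
All the $w_j$ have the same nonzero imaginary part, so $\Theta$ is holomorphic in $p$. It is $\Lat$-periodic in $p$ and homogeneous of degree two in $v$. Derivatives of $\Theta$ are always taken in $p$.

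The sums $\sum_{\abs k\le N}(w_j-\pi k)^{-1}$ converge to $\cot w_j$ and are $O(\log(2+\abs j))$ uniformly in $N$. By dominated convergence,
\begin{equation}\label{eq:lattice}
\Theta(p,v)=\lim_{N\to\infty}\sum_{\abs j,\abs k\le N}G(p-\pi(j,k),v),\qquad G(\zeta,v)=\frac{v_a^3}{\zeta_a^3\,[v,\zeta]}.
\end{equation}

Let $g\in\Lat\rtimes\mathrm{GL}(2,\Z)$, and suppose that $\sin a\ne0$ at both $p$ and $gp$. Since $\Pi$ is locally biholomorphic at these points, the lift $g_V$ with $g_0=g$ is holomorphic in the point and in $V$ near $(p,0)$. We write $g_V=g+VY_g+O(V^2)$.

\begin{lem}\label{lem:cocycle}
We have $\Theta(gp,\bar gv)=\det\bar g\cdot\Theta(p,v)+[DY_g(p)v,\bar gv]$.
\end{lem}

\begin{proof}
Since $Y_{gh}=Y_g\circ h+\bar gY_h$, this identity of meromorphic functions is preserved under composition. So it suffices to check it for the generators \eqref{eq:generators}. For the last three, $Y_g=0$, and the identity is immediate from \eqref{eq:theta}.

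For $g(a,b)=(b,a)$, the image $(a',b')=g_V(a,b)$ satisfies $\cos a'=R(a)\cos b$ and $R(a')\cos b'=\cos a$. Differentiating in $V$ gives, in the coordinates $(a,b)$,
\begin{equation*}
Y_g=\frac12\Big(-\frac{\cot b}{\sin^2a},\ \frac{\cot a}{\sin^2b}\Big),\qquad\text{so}\qquad[DY_gv,\bar gv]=\frac12\partial_v^2(\cot a\cot b).
\end{equation*}
Put $\alpha=v_a/\zeta_a$ and $\beta=v_b/\zeta_b$. Then $[v,\zeta]=\zeta_a\zeta_b(\alpha-\beta)$, and
\begin{equation*}
G(\bar g\zeta,\bar gv)+G(\zeta,v)=\frac{\alpha^3-\beta^3}{[v,\zeta]}=\frac{\alpha^2+\alpha\beta+\beta^2}{\zeta_a\zeta_b}=\frac12\partial_v^2\frac1{\zeta_a\zeta_b}.
\end{equation*}
Summing over the squares in \eqref{eq:lattice} gives the result.
\end{proof}

We now pass to real points. Let $\xi$ be a real vector transverse to $v$ with $\xi_a\ne0$, and put $W(p)=\sum_j(1+\abs j)^{-3}\sin^{-2}w_j$. On each unit segment parallel to $\xi$,
\begin{equation}\label{eq:W}
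\int W^{2/5}\le\sum_j(1+\abs j)^{-6/5}\int\abs{\sin w_j}^{-4/5}\le C.
\end{equation}
So almost every $p$ on the segment has $W(p)<\infty$ and $\sin a\ne0$. For real $w$ and for $\tau$ in a nontangential cone we have $\abs{\sin(w+\tau)}\ge c\abs{\sin w}$. By dominated convergence, at such a point $p$ both $\Theta(p+\tau\xi,v)$ and $D\Theta(p+\tau\xi,v)$ have limits as $\tau\to0$ nontangentially. We denote them by $\Theta(p,v)$ and $D\Theta(p,v)$. For bounded $a$ they are $O(W/\sin^4a)$.

\begin{lem}\label{lem:limit}
On each line parallel to $e_u$, almost every point $p$ has the following property. Consider a sequence along which $V\to0$, $m\to\infty$, and points $q,q'\in\Reg^+(H,m)$ tend to $p$. Then
\begin{equation*}
\kappa_m(q)/V\to\Theta(p,e_s).
\end{equation*}
If in addition $(q'-q)/d\to X$ for some numbers $d\ge\lambda^{-m}$, then
\begin{equation*}
\frac{\kappa_m(q')-\kappa_m(q)}{Vd}\to D\Theta(p,e_s)X.
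\end{equation*}
\end{lem}

\begin{proof}
Write $\Theta=\Theta(\cdot,e_s)$. If such a sequence exists, the forward $A$-orbit of $p$ avoids $\set{\sin a=0}$. For fixed $K$, the function $\kappa_K$ is then analytic in the point and in $V$ near $(p,0)$. It is the slope of the first row of $A^K+VDY_{f^K}+O(V^2)$. So $\kappa_K/V$ converges near $p$, together with its derivative, to
\begin{equation*}
\Theta_K=-[DY_{f^K}e_s,A^Ke_s].
\end{equation*}
Lemma \ref{lem:cocycle} and its derivative give, almost everywhere on the line,
\begin{equation*}
\Theta_K=\Theta-\lambda^{-2K}\Theta\circ A^K,\qquad D\Theta_K=D\Theta-\lambda^{-2K}(D\Theta\circ A^K)A^K.
\end{equation*}
By \eqref{eq:W} and periodicity, the length of $\set{\abs\Theta+\norm{D\Theta}>M}$ in a unit segment parallel to $e_u$ tends to zero as $M\to\infty$, uniformly in the segment. Since $A^K$ stretches such segments linearly and $\norm{A^K}=\lambda^K$, the subtracted terms tend to zero locally in measure. So along a subsequence of $K$ we have $\Theta_K\to\Theta$ and $D\Theta_K\to D\Theta$ almost everywhere on the line.

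Finally, by Lemma \ref{lem:forward}, replacing $\kappa_m$ by $\kappa_K$ changes either quotient in the statement by $O(\lambda^{-K/2})+o(1)$.
\end{proof}

The next lemma is the source of rigidity. A \emph{frame} is a pair $(\gamma,v)$, where $\gamma(\tau)=p+\tau\xi$ for $\abs\tau<2$, the point $p$ is real, $\xi$ and $v$ are real eigenvectors of $A$ with $[\xi,v]=1$, and $\sin a\ne0$ on the closure of the disc $\gamma$.

\begin{lem}\label{lem:rigidity}
Let $h,X_1,X_2$ be holomorphic for $\abs\tau<2$, and let $S\subset[-1,1]$ have positive measure.
\begin{enumerate}[(i)]
\item Suppose that two frames satisfy $h+\Theta(\gamma^+,v^+)-\Theta(\gamma^-,v^-)=0$ almost everywhere on $S$. Then there is $g\in\Lat\rtimes\mathrm{SL}(2,\Z)$ with $g\circ\gamma^-=\gamma^+$ and $\bar gv^-=v^+$. Moreover, $h=-[DY_g(\gamma^-)v^-,v^+]$.
\item Suppose that a frame satisfies
\begin{equation*}
h+D\Theta(\gamma,v)(X_1\xi+X_2v)-2X_1'\,\Theta(\gamma,v)=0
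\end{equation*}
almost everywhere on $S$. Then $X_1=X_2=h=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Privalov's uniqueness theorem \cite[Chapter III]{Koosis} says that a holomorphic function on a disc is zero if it has nontangential limit zero on a boundary set of positive measure. By conformal mapping it applies to a half-disc. So both identities hold on the whole upper half-disc.

Given a frame, write each $\omega\in\Lat$ as $p+t_\omega\xi+s_\omega v$. Since $v$ has irrational slope, the numbers $t_\omega$ are distinct and dense. Also $s_\omega\ne0$ when $\abs{t_\omega}<2$. Fix $t\in(-2,2)$ and let $\tau\to t$ vertically. If $t=t_\omega$, then
\begin{equation}\label{eq:residues}
(\tau-t)\Theta\to s_\omega^{-3},\qquad(\tau-t)^2\partial_\xi\Theta\to-s_\omega^{-3},\qquad(\tau-t)\partial_v\Theta\to3s_\omega^{-4},
\end{equation}
where the functions are evaluated at $(\gamma(\tau),v)$. For all other $t$ the three limits are zero. Indeed, $\partial_vw_j=0$, and $(\tau-t)/\sin w_j$ is bounded uniformly in $j$, so the limits can be taken term by term in \eqref{eq:theta}. The polar part at $t_\omega$ is that of $G(\zeta,v)$ with $\zeta=(\tau-t_\omega)\xi-s_\omega v$, and this gives \eqref{eq:residues}.

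(i) By the first limit, the two frames have the same set of pairs $(t_\omega,s_\omega)$ with $\abs{t_\omega}<2$. Let $g$ be the affine map $\gamma^-(t)+sv^-\mapsto\gamma^+(t)+sv^+$. It has determinant one, and it maps the points of $\Lat$ in one strip $\set{\abs t<2}$ onto those in the other. The differences of the lattice points in such a strip generate $\Lat$, because a dense subgroup of $\R$ is generated by its elements in any neighborhood of zero. Hence $g\Lat=\Lat$. The formula for $h$ now follows from Lemma \ref{lem:cocycle}.

(ii) Multiplying by $(\tau-t_\omega)^2$ and using \eqref{eq:residues}, we get $X_1(t_\omega)=0$ whenever $\abs{t_\omega}<2$. So $X_1=0$. Multiplying by $\tau-t_\omega$ then gives $X_2=0$, and finally $h=0$.
\end{proof}

\subsubsection{Scarcity of cancellations}\label{sec:cancel}

Let $\Lambda\ge1$ be a Lipschitz constant of the polynomial map $f^{-1}$ on $[-1,1]^3$. Put
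\begin{equation*}
C_1=2+3\lg\Lambda,\qquad\epsilon_0=10^{-6}\eta/C_1.
\end{equation*}
These numbers do not depend on $H$. Let $s_k^\pm$ be the direction most contracted by $Df^{\pm k}(p)$.

\begin{prop}\label{prop:cancel}
Fix $H$. Let $E_n$ be the set of $p$ such that
\begin{equation*}
\Sh(-n,0)\le\epsilon_0n,\quad\Sh(0,n)\le\epsilon_0n,\quad\sum_{\abs k\le n}\psi_H(f^kp)\le\epsilon_0n,\quad\angle(s_n^+,s_n^-)\le\lambda^{-n}.
\end{equation*}
There are $C,c>0$ such that $\mu(E_n)\le C\lambda^{-cn}$ for all $n\ge1$ and all $V<0$ close to zero.
\end{prop}

We may assume that $n$ is large in terms of $H$. Put $n_1=\lfloor n/(100C_1)\rfloor$ and $m=\lceil n/2\rceil$. The proof has five steps.
\begin{enumerate}[(1)]\itemsep0.3em
\item Reduce to an estimate on a line.
\item For most scales $\lambda^{-i}$ with $n_1\le i\le2n_1$, magnify the line to unit size by a forward iterate and by a backward iterate.
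\item Show that at most scales the holomorphic functions that compare the resulting curves satisfy a doubling bound.
\item Use Lemma \ref{lem:rigidity} to show that $E_n$ is sparse at each such scale.
\item Multiply the gains over the scales.
\end{enumerate}

\begin{proof}[Step (1)]
We may assume that
\begin{equation}\label{eq:Vlower}
\abs V\ge\lambda^{-2\epsilon_0n}.
\end{equation}
Indeed, suppose this fails and $p\in E_n$. Then all factors of $Df^{\pm n}(p)$ are within $H\lambda^{-\epsilon_0n}$ of $A^{\pm1}$, so $\norm{Df^{\pm n}(p)-A^{\pm n}}=o(\lambda^n)$. The directions $s_n^+$ and $s_n^-$ are then almost orthogonal, a contradiction.

Remove from $E_n$ the countable $\Gamma$-orbit of the two points missed by the coordinates. Remove also the points $p$ for which $f^lp$ and $\sigma_0f^lp$ are within distance $\lambda^{-n_1}$ in $\R^3$, for some $\abs l\le n_1$ and $\sigma_0\in\Sigma_0$. By Lemma \ref{lem:radius}(iii), the removed set has measure at most $Cn\lambda^{-n_1/4}$.

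At each point, one of the vectors $e\in\set{e_u,e_s}$ makes an angle at least $\pi/4$ with $s_n^+$. Fix $e$ and a unit segment in $\R^2$ parallel to $e$. Let $E$ be the set of remaining points of $E_n$ on this segment at which $e$ has that property. By Fubini's theorem it suffices to show that $E$ has length at most $C\lambda^{-cn}$.

Let $p\in E$. By \eqref{eq:angles} and \eqref{eq:shortfall},
\begin{equation}\label{eq:converge}
\angle(s_k^\pm,s_n^\pm)\le C\lambda^{-2k+3\epsilon_0n},\qquad k\le n.
\end{equation}
So the column $Df^{\pm k}(p)e$ is dominant for $n_1/2\le k\le n$.

Complete $e$ to an orthonormal basis with $[e,e^\perp]=1$. We call $\theta$ the \emph{coordinate} of the line spanned by $e^\perp+\theta e$. Let $\theta(p)$ be the coordinate of $s_n^+$. A unit vector $w$ satisfies $\sin\angle(w,s_k^\pm)\le\abs{Df^{\pm k}w}/\norm{Df^{\pm k}}$. Together with \eqref{eq:converge}, this gives for either sign and $n/2\le k\le n$:
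\begin{equation}\label{eq:common}
\text{if }\abs{Df^{\pm k}(p)w}\le\lambda^{n/10},\text{ then }\R w\text{ has coordinate }\theta(p)+O(\lambda^{-n/3}).
\end{equation}
This completes the reduction.
\end{proof}

\begin{proof}[Step (2)]
Let $p\in E$. Call $j\in[0,n]$ a \emph{good forward time} if it is tempered in $[0,n]$ and the shortfall between $j$ and $k$ is at most $\frac\eta2\abs{k-j}$ for all $k\in[0,n]$. Define good backward times in the same way, using the times $-j$ and $-k$ in $[-n,0]$. By the Pliss count and \eqref{eq:tempered}, at most $8\epsilon_0n/\eta$ times are bad in each direction.

At a good time $j$ we have $f^{\pm j}p\in\Reg^\mp(\lambda H,j)\cap\Reg^\pm(\lambda H,n-j)$. If also $j\ge n_1/2$, then $Df^{\pm j}(p)e$ is almost parallel to $e_u^\pm$, by Lemma \ref{lem:backward}(i). Lemmas \ref{lem:backward}(ii) and \ref{lem:forward}(i) then give
\begin{equation}\label{eq:growth}
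\begin{aligned}
\abs{Df^{\pm k}(p)e}&\le C\lambda^{(k-j)/2}\norm{Df^{\pm j}(p)}&&(0\le k\le j),\\
\abs{Df^{\pm k}(p)e}&\ge c\norm{Df^{\pm(k-j)}(f^{\pm j}p)}\,\norm{Df^{\pm j}(p)}&&(j\le k\le n).
\end{aligned}
\end{equation}

For an integer $i\in[n_1,2n_1]$, let $j^\pm=j^\pm(i)$ be the least $j\ge0$ with $\norm{Df^{\pm(j+1)}(p)}\ge\lambda^i$. It is nondecreasing in $i$, and $\abs{j^\pm-i}\le\epsilon_0n+1$. Call $i$ a \emph{good scale} for $p$ if $j^+$ and $j^-$ are good times in their directions. In that case
\begin{equation*}
\lambda^{i-2}\le\norm{Df^{\pm j^\pm}(p)}<\lambda^i.
\end{equation*}
A given time equals $j^\pm(i)$ for at most $2+\phi$ scales, with $\phi$ evaluated at the corresponding step. So at most $40\epsilon_0n/\eta\le n_1/100$ scales are bad.

\begin{claim}\label{claim:regular}
Let $i$ be a good scale for $p\in E$. Suppose that $0\le k\le n/4$ and $1/C'\le\lambda^{-i}\abs{Df^{\pm k}(p)e}\le C'$. Then $f^{\pm k}p\in\Reg^\pm(H',m)$, where $H'$ depends only on $H$ and $C'$. For the sign $-$, we also have $\sigma_0f^{-k}p\in\Reg^+(H',m)$ for all $\sigma_0\in\Sigma_0$.
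\end{claim}

Indeed, \eqref{eq:growth} bounds $\abs{k-j^\pm}$. So $q=f^{\pm k}p$ satisfies the inequalities that define regularity, even with $\eta/2$ in place of $\eta$. For the sign $-$, temperedness also gives $\rho(\sigma_0f^{-l}q)\ge c\lambda^{-\eta l/2}$ and $\norm{D\sigma_0(f^{-l}q)}\le C\lambda^{\eta l/2}$ for $0\le l\le m$. The last assertion follows from $f^l\sigma_0=\sigma_0f^{-l}$.

Put $\ell_i=\delta_2\lambda^{-i}$, where $\delta_2$ is a small constant depending on $H$. At a good scale define
\begin{equation*}
\gamma_i^\pm(\tau)=f^{\pm j^\pm}(p+\ell_i\tau e),\qquad\tau\in\C,\ \abs\tau\le2.
\end{equation*}
By Lemma \ref{lem:backward} these curves are holomorphic. Their derivatives are within $C\abs V$ of a constant real multiple of $e_u^\pm$, whose length is comparable to $\delta_2$. For small $\delta_2$ they stay within distance $\frac12\rho(\gamma_i^\pm(0))$ of $\gamma_i^\pm(0)$.

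Let $\vartheta_i^\pm(\tau)$ be the coordinate of the line at $p+\ell_i\tau e$ that $Df^{\pm j^\pm}$ maps to the direction $e_s^\pm$. It is holomorphic and bounded by $C$. Write $(\gamma_i^\pm)'=(u',s')$ in the basis $(e_u^\pm,e_s^\pm)$. Since the determinant is one, the line that is mapped to the direction $(\kappa,1)$ has coordinate
\begin{equation}\label{eq:pullback}
\vartheta_i^\pm+\ell_i^2\,Q(\kappa,(\gamma_i^\pm)'),\qquad\text{where}\quad Q(\kappa,(u',s'))=\frac{\kappa}{u'(u'-\kappa s')}.
\end{equation}

Finally, let $\Sigma(n)=\set{\sigma_0f^{2l}:\sigma_0\in\Sigma_0,\ \abs l\le n_1/10}$. For $\sigma\in\Sigma(n)$, define germs $\gamma_i^\sigma$ and $\vartheta_i^\sigma$ at $\tau=0$ in the same way as $\gamma_i^+$ and $\vartheta_i^+$, with $f^{j^+}\sigma$ in place of $f^{j^+}$. Formula \eqref{eq:pullback} holds for them as well.
\end{proof}

\begin{proof}[Step (3)]
Let $\norm\cdot_t$ denote the supremum on $\set{\abs\tau<t}$. We take it to be infinite for a germ with no holomorphic extension to that disc. At a good scale put
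\begin{align*}
h_i&=\frac{\vartheta_i^+-\vartheta_i^-}{V\ell_i^2},&M_i&=1+\norm{h_i}_1,\\
\Phi_i^\sigma&=\Big(\gamma_i^\sigma-\gamma_i^+,\ \frac{\vartheta_i^\sigma-\vartheta_i^+}{V\ell_i^2}\Big),&d_i&=\min\Big(1,\ \min_{\sigma\in\Sigma(n)}\norm{\Phi_i^\sigma}_1\Big).
\end{align*}
The last minimum is also taken over the lifts of $\gamma_i^\sigma$. Thus $d_i$ measures how nearly a reversing symmetry matches the two sides. We have
\begin{equation}\label{eq:range}
1\le M_i\le\lambda^{5n_1},\qquad1\ge d_i\ge\lambda^{-C_1n_1}\ge\lambda^{-n/100}.
\end{equation}
The bound on $M_i$ follows from \eqref{eq:Vlower}. For $d_i$, let $\sigma=f^{-l}\sigma_0f^l$. The points $\gamma_i^\sigma(0)$ and $\gamma_i^+(0)$ are the images of $\sigma_0f^lp$ and $f^lp$ under $f^{j^+-l}$, and $0\le j^+-l\le3n_1$. By Step (1), their distance in $\R^3$ is at least $\Lambda^{-3n_1}\lambda^{-n_1}$. Since $\Pi_V$ is $C$-Lipschitz near $\gamma_i^+(0)$, the bound follows for large $n$.

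\begin{claim}\label{claim:propagate}
There is $C_2>1$ such that for any good scales $i<i'$:
\begin{enumerate}[(i)]
\item $1+\norm{h_{i'}}_2\le C_2^{i'-i}M_i$;
\item if $C_2^{i'-i}\norm{\Phi_i^\sigma}_1\le1$, then $\norm{\Phi_{i'}^\sigma}_2\le C_2^{i'-i}\norm{\Phi_i^\sigma}_1$ for a suitable lift.
\end{enumerate}
\end{claim}

To prove this, put $L=\lambda^{i'-i}\ge4$, $k=j^+(i')-j^+(i)$ and $q=\gamma_i^+(0)$. By \eqref{eq:growth}, $\norm{Df^k(q)}\le CL$. Lemma \ref{lem:backward} applies to $q$ and $k$. It shows that $f^k$ is holomorphic on a ball $B=B(q,c/L)$, with $\norm{Df^k}\le CL$, and that the first row of $Df^k(q)$ is dominant. Let $\kappa$ be the slope of the first row of $Df^k$. It is $O(\abs V)$ at $q$ by Lemma \ref{lem:forward}(i), and hence on all of $B$ by Lemma \ref{lem:backward}(ii).

The constant $c$ here does not depend on $\delta_2$. So for small $\delta_2$ we have $\gamma_i^+(\tau)\in\frac12B$ when $\abs\tau<2/L$. For these $\tau$, \eqref{eq:pullback} gives
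\begin{equation}\label{eq:transport}
\begin{aligned}
\gamma_{i'}^+(L\tau)&=f^k(\gamma_i^+(\tau)),\\
\vartheta_{i'}^+(L\tau)&=\vartheta_i^+(\tau)+\ell_i^2\,Q\big(\kappa(\gamma_i^+(\tau)),(\gamma_i^+)'(\tau)\big).
\end{aligned}
\end{equation}
The same holds on the backward side. Hence $\norm{h_{i'}}_2\le L^2(\norm{h_i}_1+C)$, which gives (i).

For (ii), put $d=\norm{\Phi_i^\sigma}_1$. On $\abs\tau<2/L$ the curves $\gamma_i^\sigma$ and $\gamma_i^+$, and their derivatives, differ by at most $2d$. If $C_2$ is large, $\gamma_i^\sigma$ stays in $\frac34B$ there. Then \eqref{eq:transport} with the superscript $\sigma$ extends $\gamma_{i'}^\sigma$ and $\vartheta_{i'}^\sigma$ to the disc of radius two. On $\frac34B$ we have $\norm{D\kappa}\le C\abs VL$. Subtracting the two versions of \eqref{eq:transport} gives $\norm{\Phi_{i'}^\sigma}_2\le CL^3d$. The claim is proved.

By the claim, $M_{i'}\le C_2^{i'-i}M_i$ and $d_{i'}\le C_2^{i'-i}d_i$. So along the sequence of good scales, the total increase of $\lg M_i$ and of $\lg d_i$ is $O(n_1)$. By \eqref{eq:range}, the total decrease is $O(n_1)$ as well. Call $i$ \emph{very good} if $i-1$ and $i$ are good, $M_{i-1}\le C_3M_i$, and $d_{i-1}\le C_3d_i$. If $C_3$ is large enough, every $p\in E$ has at least $0.9n_1$ very good scales.

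Put $C_4=C_2C_3$. At a very good scale, Claim \ref{claim:propagate} gives
\begin{gather}
\norm{h_i}_2\le C_4M_i,\label{eq:double1}\\
d_i\le\norm{\Phi_i^\sigma}_1\le\norm{\Phi_i^\sigma}_2\le C_4d_i\quad\text{for some }\sigma\in\Sigma(n),\text{ provided }d_i<1/C_4.\label{eq:double2}
\end{gather}
In \eqref{eq:double2}, $\sigma$ is a minimizer at the scale $i-1$.
\end{proof}

\begin{proof}[Step (4)]
We prove the following local statement.

\begin{claim}\label{claim:sparse}
There is an integer $K\ge1$ such that the following holds for all large $n$ and all $V<0$ close to zero. If $i$ is very good for $p\in E$, then the set
\begin{equation*}
S=\set{\tau\in[-1,1]:\ p+\ell_i\tau e\in E,\text{ and }i\text{ is a good scale for this point}}
\end{equation*}
can be covered by at most $\lambda^K/16$ intervals of length $\lambda^{-K}$.
\end{claim}

Suppose not. Then there is a sequence of counterexamples with $K\to\infty$, $n\to\infty$ and $V\to0$. We omit the index of the sequence and the subscript $i$, and we pass to subsequences freely. The $\lambda^{-K}$-neighborhood of $S$ has length at least $1/16$. So the closures of the sets $S$ converge in the Hausdorff metric to a compact set $S_\infty$ of length at least $1/16$.

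After translating the lifts, the curves $\gamma^\pm$ converge to $\gamma_\infty^\pm(\tau)=p^\pm+\tau\xi^\pm$, where $\xi^\pm$ is a nonzero multiple of $e_u^\pm$. Let $v^\pm$ be the multiple of $e_s^\pm$ with $[\xi^\pm,v^\pm]=1$. Then $(\gamma_\infty^\pm,v^\pm)$ are frames. By \eqref{eq:Vlower} and \eqref{eq:range}, the error in \eqref{eq:common} is negligible at our scale:
\begin{equation}\label{eq:error}
\frac{\lambda^{-n/3}}{\abs V\ell^2}=o(d).
\end{equation}

\emph{First we show that $d\to0$.} Let $\tau\in S$ and $q=p+\ell\tau e$. Claim \ref{claim:regular}, applied to $q$ with the times $j^\pm$ of $p$, gives $\gamma^\pm(\tau)\in\Reg^\pm(H',m)$. Put $\kappa^\pm=\kappa_m^\pm(\gamma^\pm(\tau))$, which is $O(\abs V)$. Let $w$ be a unit vector at $q$ that $Df^{\pm j^\pm}$ maps to the direction $(\kappa^\pm,1)$. By Lemma \ref{lem:forward}(i),
\begin{equation*}
\abs{Df^{\pm(j^\pm+m)}(q)w}\le C\lambda^{3n_1}\le\lambda^{n/10}.
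\end{equation*}
So \eqref{eq:common} applies for both signs. With \eqref{eq:pullback} and \eqref{eq:error} it gives, uniformly on $S$,
\begin{equation}\label{eq:match1}
h+\frac{Q(\kappa^+,(\gamma^+)')}V-\frac{Q(\kappa^-,(\gamma^-)')}V=o(1).
\end{equation}

The two quotients are bounded. If $M\to\infty$, then by \eqref{eq:double1} and Montel's theorem $h/M$ converges to a holomorphic function of supremum one on the unit disc. By \eqref{eq:match1} this function vanishes on $S_\infty$, which is impossible. So $M$ is bounded, and $h$ converges to a holomorphic function $h_\infty$ on $\abs\tau<2$. By Lemma \ref{lem:limit} and the homogeneity of $\Theta$,
\begin{equation*}
h_\infty+\Theta(\gamma_\infty^+,v^+)-\Theta(\gamma_\infty^-,v^-)=0\qquad\text{almost everywhere on }S_\infty.
\end{equation*}

Let $g$ be given by Lemma \ref{lem:rigidity}(i). It exchanges the eigenlines of $A$, so it defines an element of $\Sigma$. If $\Sigma$ is empty, this is already a contradiction. Otherwise put $\sigma=f^{-j^+}gf^{-j^-}=gf^{j^+-j^-}$. Since $g$ is fixed and $\abs{j^+-j^-}\le2\epsilon_0n+2$, we eventually have $\sigma\in\Sigma(n)$. Also $\gamma^\sigma=g_V\circ\gamma^-\to\gamma_\infty^+$. Apply \eqref{eq:pullback} on the backward side to the direction of
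\begin{equation*}
(Dg_V)^{-1}v^+=v^--V\bar g^{-1}DY_gv^-+O(V^2).
\end{equation*}
We obtain
\begin{equation*}
\frac{\vartheta^\sigma-\vartheta^-}{V\ell^2}\to-[DY_g(\gamma_\infty^-)v^-,v^+]=h_\infty.
\end{equation*}
Hence $\norm{\Phi^\sigma}_1\to0$, and so $d\to0$.

\emph{Next we linearize in $d$.} Let $\sigma$ now be given by \eqref{eq:double2}. Then $\Phi^\sigma/d$ converges on $\abs\tau<2$ to a holomorphic map $(X,\tilde h)$ that is not identically zero. Write $f^{j^+}\sigma=\sigma_0f^{-k}$ with $\sigma_0\in\Sigma_0$ and $n_1/2\le k\le5n_1/2$.

Let again $\tau\in S$ and $q=p+\ell\tau e$. The vector $(\gamma^\sigma)'(\tau)$ is close to $(\gamma^+)'(\tau)$. By Lemma \ref{lem:radius}(i) at $\gamma^+(0)$, the derivative of $\sigma_0^{-1}$ at $\gamma^\sigma(\tau)$ is bounded. So $\abs{Df^{-k}(q)e}$ is comparable to $\lambda^i$. Claim \ref{claim:regular} gives $\gamma^\sigma(\tau)\in\Reg^+(H',m)$, after enlarging $H'$.

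Put $\kappa^\sigma=\kappa_m(\gamma^\sigma(\tau))$. Let $w$ be a unit vector at $q$ that $D(f^{j^+}\sigma)$ maps to the direction $(\kappa^\sigma,1)$. Since $f^{-k-m}=\sigma_0^{-1}f^mf^{j^+}\sigma$, we have
\begin{equation*}
\abs{Df^{-k-m}(q)w}\le C\lambda^{\eta m+3n_1}\le\lambda^{n/10}.
\end{equation*}
As before, \eqref{eq:common}, \eqref{eq:pullback} and \eqref{eq:error} give, uniformly on $S$,
\begin{equation}\label{eq:match2}
\frac{\vartheta^\sigma-\vartheta^+}{V\ell^2d}+\frac{Q(\kappa^\sigma,(\gamma^\sigma)')-Q(\kappa^+,(\gamma^+)')}{Vd}=o(1).
\end{equation}

We have $Q=\kappa/u'^2+\kappa^2s'/(u'^2(u'-\kappa s'))$. By Lemma \ref{lem:forward}, $\kappa^+=O(\abs V)$ and $\kappa^\sigma-\kappa^+=O(\abs Vd)$. So the second summand contributes only $O(\abs V)$ to \eqref{eq:match2}. Write $X=X_1\xi^++X_2v^+$. Passing to the limit by Lemma \ref{lem:limit}, we get
\begin{equation*}
\tilde h+D\Theta(\gamma_\infty^+,v^+)X-2X_1'\,\Theta(\gamma_\infty^+,v^+)=0\qquad\text{almost everywhere on }S_\infty.
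\end{equation*}
By Lemma \ref{lem:rigidity}(ii), $(X,\tilde h)=0$. This contradiction proves the claim.
\end{proof}

\begin{proof}[Step (5)]
For each $p\in E$, some residue class modulo $K$ contains at least $0.9n_1/K$ very good scales. Divide $E$ according to this class and to the set of very good scales in it. There are at most $C2^{n_1/K}$ parts.

Fix one part and a scale $i$ in its class. Suppose that the part is covered by intervals of length $\ell_i$. It can then be covered by intervals of length $\ell_{i+K}$ of at most twice the total length. If $i$ is very good for this part, apply Claim \ref{claim:sparse} at one point of the part in each interval that meets it. This improves the factor $2$ to $1/16$. Going through the scales of the class, we find that the length of $E$ is at most
\begin{equation*}
C\,2^{n_1/K}\cdot2^{n_1/K}\cdot16^{-0.9n_1/K}\le C\,2^{-n_1/K}.
\end{equation*}
This completes the proof of Proposition \ref{prop:cancel}.
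\end{proof}

\subsubsection{A uniform bound on the mean shortfall}\label{sec:closing}

Put $\epsilon=\epsilon_0\eta^2/200$. Fix $H$ so that $\psi=\psi_H$ satisfies $\int\psi\,d\mu_0\le\epsilon/4$ on the level $V=0$. In this section $o(1)$ denotes a quantity that tends to zero as $V\to0$, \emph{uniformly in $N$}.

\begin{prop}\label{prop:quadratic}
There is $C_5$ such that $\Delta_N\le C_5\Delta_N^2+o(1)$ for all $N\ge1$.
\end{prop}

\begin{proof}
We first show that
\begin{equation}\label{eq:first}
\Delta_N\le\frac2N\sum_{t=0}^N\mu(F_t^-(\eta))+o(1).
\end{equation}
By invariance of $\mu$, the number $N\Delta_N$ is the sum over $0\le t<N$ of the integrals of
\begin{equation*}
\Sh(-t,1)-\Sh(-t,0)=1+2\phi(p)-\lg\frac{\norm{Df(p)P}}{\norm P},\qquad P=Df^t(f^{-t}p).
\end{equation*}
This function is at most $2+3\phi$. Fix a large $H'$. On $\Reg^-(H',t)$ the function tends to zero with $V$, uniformly in $p$ and $t$. For bounded $t$ this holds because $P\to A^t$ and $Df(p)\to A$. For large $t$, use that the major axis of the image of the unit circle under $P$ is within $C(\abs V+\norm P^{-2})$ of $\R e_u$, by Lemma \ref{lem:backward}(i). By \eqref{eq:shortfall} and Lemma \ref{lem:radius}(ii), the complement of $F_t^-(\eta)\cup\Reg^-(H',t)$ has measure at most $C(H')^{-c}$, with constants depending only on $A$. Since $H'$ is arbitrary, \eqref{eq:first} follows.

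Now fix $p$. Call an interval $J=[i,j]\subset[0,N]$ of length $L=j-i$ \emph{slow} if $\Sh(i,j)>\eta L$. The sum in \eqref{eq:first} is the mean number of right endpoints of slow intervals. Given a large integer $L_0$, call a slow interval \emph{exceptional} in each of the following cases:
\begin{enumerate}[(a)]
\item $L<L_0$;
\item $L\ge L_0$ and $\sum_{k\in J}(\phi+\psi)(f^kp)>\epsilon L$;
\item $L\ge L_0$ and $f^kp\in E_n$ for some $k\in J$, where $n=\lfloor\eta L/5\rfloor$.
\end{enumerate}

Consider the measure of the set of $p$ for which a given time is the right endpoint of an exceptional interval. Case (a) contributes at most $\mu(F_{L_0}^-(\eta))$, which tends to zero with $V$. By Proposition \ref{prop:cancel}, case (c) contributes at most $C\sum_{L\ge L_0}L\lambda^{-cL}$.

For case (b), put $\Psi=L_0^{-1}\sum_{0\le k<L_0}(\phi+\psi)\circ f^k$. The average of $\Psi$ over the $L+L_0$ times ending at $j$ exceeds $\epsilon/2$. So the average of $(\Psi-\epsilon/4)^+$ exceeds $\epsilon/4$. By the maximal ergodic theorem, case (b) contributes at most
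\begin{equation*}
\frac4\epsilon\int(\Psi-\epsilon/4)^+\,d\mu.
\end{equation*}
By uniform integrability, as $V\to0$ this tends to the same integral for the linear map $A$, for which $\phi=0$. Since $A$ is ergodic, that integral tends to zero as $L_0\to\infty$. Hence the mean number of right endpoints of exceptional intervals is an arbitrarily small multiple of $N$, if we take first $L_0$ large and then $\abs V$ small.

Let now $J$ be slow and not exceptional. Let $t_+$ be the least $t\in J$ with $\Sh(t,j)\le\epsilon(j-t)$. Let $t_-$ be the greatest $t\in J$ with $\Sh(i,t)\le\epsilon(t-i)$. We claim that
\begin{equation}\label{eq:gap}
t_+-t_->10\epsilon L/\eta.
\end{equation}
Suppose not, and put $t=t_+$. By \eqref{eq:shortfall} and the failure of (b), both $\Sh(i,t)$ and $\Sh(t,j)$ are at most $21\epsilon L/\eta\le\epsilon_0n$. Put $P=Df^{t-i}(f^ip)$ and $P'=Df^{j-t}(f^tp)$. Since $J$ is slow,
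\begin{equation}\label{eq:loss}
\norm{P'P}\le\lambda^{-\eta L/2}\norm P\norm{P'}.
\end{equation}
The left side is at least $\norm{P'}/\norm P$ and at least $\norm P/\norm{P'}$. So both norms are at least $\lambda^{\eta L/4}$, and therefore $t-i\ge n$ and $j-t\ge n$. The left side of \eqref{eq:loss} is also at least
\begin{equation*}
\norm P\norm{P'}\sin\angle(s_{t-i}^-,s_{j-t}^+),
\end{equation*}
with the directions taken at $f^tp$. Using \eqref{eq:angles} as in \eqref{eq:converge}, we get
\begin{equation*}
\angle(s_n^-,s_n^+)\le C\lambda^{-\eta L/2}+C\lambda^{-2n+3\epsilon_0n}\le\lambda^{-n}
\end{equation*}
for large $L_0$. Thus $f^tp\in E_n$, which is case (c). This contradiction proves \eqref{eq:gap}.

By \eqref{eq:gap} and \eqref{eq:tempered}, at least $\epsilon L$ of the times $t$ with $t_-<t<t_+$ are tempered in $J$. Take such a $t$. By the choice of $t_+$, there is a least $k^+\in[1,j-t]$ with $\Sh(t,t+k^+)>\epsilon k^+$. Minimality and \eqref{eq:shortfall} control $\norm{Df^k(f^tp)}$ for $k<k^+$. By temperedness, the last step has norm at most $C\lambda^{\eta k^+/2}$. Hence $f^tp\in\Reg^+(H'',k^+)$, with $H''$ depending only on $H$. The same argument applies backward in time. So $f^tp$ belongs to the set $Z_t$ of Proposition \ref{prop:product} with the parameters $H''$, $\alpha=\epsilon$, $N^+=N-t$ and $N^-=t$.

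The union of the slow intervals that are not exceptional has a subcover in which each time is covered at most twice. So this union contains at most $(4/\epsilon)\,\#\set{t\in[0,N]:f^tp\in Z_t}$ times. By \eqref{eq:first} and Proposition \ref{prop:product},
\begin{equation*}
\Delta_N\le\frac CN\sum_{t=0}^N\mu(F_{N-t}^+(\epsilon/2))\,\mu(F_t^-(\epsilon/2))+o(1),
\end{equation*}
where $C$ does not depend on $L_0$. The first factor is nonincreasing in $t$ and the second is nondecreasing. By Chebyshev's sum inequality and \eqref{eq:pliss}, the sum is at most $(2N\Delta_N/\epsilon)^2/(N+1)$. The proposition follows.
\end{proof}

We can now finish the proof of (1). By \eqref{eq:shortfall}, $\Delta_{N+1}\le\Delta_N+3/N$ for small $\abs V$. Fix an integer $N_0\ge12C_5$. We know that $\Delta_N=o(1)$ for $N\le N_0$. If $N\ge N_0$ and $\Delta_N\le1/(4C_5)$, then $\Delta_{N+1}\le1/(2C_5)$. So $\Delta_{N+1}$ is at most twice the error term in Proposition \ref{prop:quadratic}, which is again below $1/(4C_5)$ for small $\abs V$. By induction,
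\begin{equation}\label{eq:uniform}
\sup_{N\ge1}\Delta_N\to0\qquad\text{as }V\to0^-.
\end{equation}

The flat metric and the metric induced from $\R^3$ differ by a factor at most $Cr^{-C}$, and $\log r$ is integrable. So they give the same Lyapunov exponents almost everywhere. Let $\chi$ be the upper exponent of $f$. By \eqref{eq:shortfall} and Fatou's lemma,
\begin{equation*}
\int\abs{\chi-\log\lambda}\,d\mu\le\log\lambda\cdot\sup_N\Delta_N\to0.
\end{equation*}
Since $f$ is a power of $T$, statement (1) follows from this and Pesin's formula. \qed

\subsection{Proof of Theorem \ref{thm:main}, (2) and (3)}

We use the following theorem; see \cite{Pesin1977,Barreira2007}.

\begin{thm}[Pesin]\label{thm:pesin}
Let $g$ be a $C^2$ diffeomorphism of a closed surface that preserves a smooth area. Let $\mathcal{E}$ be an ergodic component of positive area with nonzero exponents. Then $\mathcal{E}$ splits into a finite number $k$ of sets that $g$ permutes cyclically, and $g^k$ is Bernoulli on each of them.
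\end{thm}

Take $H$ large, and let $\delta_1$ be given by Lemma \ref{lem:box}. By Lemma \ref{lem:radius}(ii), on the level $V=0$ there is a compact set $X$ of positive area and diameter less than $\delta_1$ such that
\begin{equation*}
\rho(A^kp)\ge2H^{-1}\lambda^{-\eta\abs k}\qquad\text{for all }p\in X,\ k\in\Z.
\end{equation*}
Using the flat coordinates, put $X_V=X\cap\Reg^+(H,\infty)\cap\Reg^-(H,\infty)$, where the regular sets are those of the level $V$.

The area of $X\setminus X_V$ tends to zero with $V$. Indeed, for fixed $K$, the conditions on $\rho$ with $\abs k\le K$ hold on $X$ for small $\abs V$, by continuity. Those with $\abs k>K$ fail on a set of measure at most $C\lambda^{-cK}$. The conditions on the norms can fail only on the increasing unions $\bigcup_tF_t^\pm(\eta)$. By \eqref{eq:pliss}, each of these has measure at most $\sup_N\Delta_N/\eta$, which tends to zero by \eqref{eq:uniform}.

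We now apply Hopf's argument. The set $X_V$ lies in one box. Fix $k\ge1$ and a continuous function on $\Sph_V$, and consider its upper Birkhoff averages under $f^k$. By Lemma \ref{lem:box}, on the product set $U^+(X_V)\times U^-(X_V)$ the forward average depends only on $U^+$, and the backward average only on $U^-$. The two agree almost everywhere. By Fubini's theorem they are almost everywhere constant on this set. So for every $k\ge1$, the set $X_V$ lies, up to a null set, in one ergodic component of $f^k$.

Consequently $\mathcal{E}_V=\bigcup_{j\in\Z}f^jX_V$ is an ergodic component of $f$, and its exponent is at least $(1-\eta)\log\lambda$. For fixed $j$, the area preserving maps $f^{-j}$ converge to $A^{-j}$ almost everywhere as $V\to0$. So the area of $f^jX_V\mathbin{\triangle}A^jX$ tends to zero. Since $A$ is ergodic, it follows that $\mu(\mathcal{E}_V)\to1$.

Since $A$ is mixing, there is $j$ such that both $A^jX$ and $A^{j+1}X$ meet $X$ in positive area. For small $\abs V$ the same holds for $f$ and $X_V$. Let $k$ be the number given by Theorem \ref{thm:pesin} for $f$ and $\mathcal{E}_V$. The set $X_V$ lies in one of the $k$ pieces, so $k$ divides both $j$ and $j+1$. Hence $k=1$, and $f$ is Bernoulli on $\mathcal{E}_V$.

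Finally, $T$ permutes the ergodic components of $f$, so it preserves $\mathcal{E}_V$ up to a null set once $\mu(\mathcal{E}_V)>\frac12$. All powers of $T$ are ergodic on $\mathcal{E}_V$, because all powers of $f$ are. By Theorem \ref{thm:pesin}, $T$ is Bernoulli there. Changing $\mathcal{E}_V$ by a null set gives (2) and (3). \qed

\subsection{Proof of Theorem \ref{thm:main}, (4) and (5)}\label{sec:last}

Let $\nu$ be the normalized area on $\mathcal{E}_V$. It is ergodic, so its support is transitive. Its exponents are $\pm\chi_V$, and by Pesin's formula its entropy is $\chi_V>0$.

We use two facts, due to Katok, about an ergodic measure of positive entropy for a $C^2$ diffeomorphism of a closed surface \cite{Katok1980,KatokMendoza,ACW2021}. Its support lies in the closure of the hyperbolic periodic points. Also, there are horseshoes that carry ergodic measures whose entropy and exponents are arbitrarily close to its own. By Young's formula \cite{Young1982}, an ergodic measure with entropy $h$ and exponents $\chi^+>0>\chi^-$ has Hausdorff dimension $h/\chi^++h/\abs{\chi^-}$. For the measures that approximate $\nu$, this tends to two. This proves (4).

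Now let $T$ be the Fibonacci trace map. By \cite[Theorem 1.1(7) and Section 2.4]{Yessen2015}, for a residual set of $V<0$ close to zero, $T_V$ has generic elliptic periodic points, that is, elliptic points that satisfy the nondegeneracy conditions of the KAM theorem. Such points persist under small changes of $V$, so they exist for an open and dense set of $V<0$ close to zero. Each of them is surrounded by KAM circles that fill a set of positive area. Together with (2), and after moving $V_0$ closer to zero, this proves (5). \qed

\end{document}
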